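\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Aug}{\mathcal{A}ug_+}
\newcommand{\Rep}{\mathcal{R}ep_+}
\newcommand{\mh}{\mu\mathit{hom}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\ms}{SS}
\DeclareMathOperator{\supp}{supp}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title{Augmentations are sheaves in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

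\begin{abstract}
For a closed Legendrian submanifold \(\Lambda\) of a \(1\)-jet space \(J^1X\), we prove that the augmentation category is \(A_\infty\)-equivalent to the category of sheaves on \(X\times\R\) that have microsupport on \(\Lambda\), have microlocal rank \(1\), and vanish near \(X\times\{-\infty\}\). The result holds in every dimension, over the integers and over every field, and it extends to representations of any finite rank.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{STZ}, Shende-Treumann-Zaslow conjectured that augmentations of the Chekanov-Eliashberg DGA of a Legendrian link correspond to sheaves of microlocal rank \(1\). In \cite{NRSSZ}, Ng-Rutherford-Shende-Sivek-Zaslow introduced a unital version \(\Aug\) of the category of Bourgeois-Chantraine \cite{BC}, and proved the conjecture for links in \(\R^3\). In \cite{Liu1}, Liu defined \(\Aug\) in all dimensions, over a field of characteristic \(2\), and proved that it is a Legendrian invariant. We identify this category with the category of sheaves in every \(1\)-jet space. The proof works over \(\Z\) and over any field. It also works for representations of any finite rank, a statement conjectured in \(\R^3\) by Chantraine-Ng-Sivek \cite{CNS}.

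There are several earlier results in this direction. Rutherford-Sullivan \cite{RS} associate a sheaf to an augmentation of a Legendrian surface. The surgery formula \cite{EL,AE}, together with \cite{GPS3}, relates sheaves to modules over the DGA with based loop space coefficients. The closest work is \cite{Liu2}, which treats representations over any field and places them in a partially wrapped contact Fukaya category. That category is shown to be Morita equivalent to a category of wrapped sheaves, for subanalytic stops and under an extra assumption in dimensions \(4\) and \(5\). This does not determine which sheaves come from representations of \(\Lambda\). In fact, it is stated in \cite{Liu2} that the augmentation-sheaf correspondence fails in \(J^1S^2\). Our theorem includes \(J^1S^2\), and we discuss that example in Remark \ref{conormals}.

In outline, the sheaf of an augmentation records the filtered Floer complexes of \(\Lambda\) with the \(1\)-jets of all functions on \(X\). For embedded Lagrangians this idea is due to Viterbo \cite{Vit}, and it is made functorial in \cite{GVZ}. In a short action window no augmentation is needed, and the construction gives a version of Guillermou's doubled sheaf \cite{Gui,AI}. Our main computation says that the jump in the sheaf morphisms at the length of a Reeb chord is generated by multiplication with that chord. It comes down to counting one small triangle, and full faithfulness follows from it.

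To recover an augmentation from a sheaf, we map the sheaf to the double and lengthen the window. At each Reeb chord, the obstruction to extending the map dictates the value of the augmentation on that chord. This adapts Fukaya's construction of a bounding cochain from a cyclic element \cite[Proposition 6.6]{Fuk}. See \cite{IK} for a related obstruction theory for sheaves.

We take as known the usual transversality, compactness, gluing and orientation theory for exact holomorphic polygons \cite{EES1,EES2,Sei}. Our results concern \(1\)-jet spaces only, and we claim nothing new about the other contactizations treated in \cite{Liu1}.

Section \ref{background} fixes conventions and recalls the facts about sheaves that we use. Section \ref{construction} constructs the sheaf of a representation. Section \ref{equivalence} proves the following result, which is stated in full as Theorem \ref{main}.

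\begin{thm}\label{intro}
Let \(\kk\) be a commutative ring of finite global dimension. Let \(\Lambda\subset J^1X\) be a closed Legendrian with a Maslov potential and, unless \(2=0\) in \(\kk\), a spin structure on \(T\Lambda-TX\). For every rank \(r\), there is an \(A_\infty\)-equivalence
\[\Rep^r(\Lambda)\simeq\Sh^r(\Lambda).\]
In particular \(\Aug(\Lambda)\simeq\Sh^1(\Lambda)\). These categories are independent of all auxiliary choices and invariant under Legendrian isotopy.
\end{thm}

\section{Background}\label{background}

Throughout, \(\kk\) is as in Theorem \ref{intro} and \(X\) is a connected manifold of dimension \(n\geq1\). We assume that \(X\) is closed until Theorem \ref{main}.

\subsection{Legendrian contact homology}\label{lch}

Give \(J^1X=T^*X\times\R\) the contact form \(dz-y\,dx\), and let \(\Pi\) be the projection to \(T^*X\). We write \(L+c\) for the translate of \(L\) in the \(z\)-direction. A \emph{brane} is a closed Legendrian with the data in Theorem \ref{intro}. The \(1\)-jet \(j^1u\) of a smooth function is canonically a brane.

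A \emph{corner} from \(L\) to \(L'\) is a pair \(q=(p,p')\in L\times L'\) with \(\Pi(p)=\Pi(p')\). Its \emph{action} is \(A(q)=z(p')-z(p)\), so Reeb chords are the corners of positive action. A corner is \emph{transverse} if the two Lagrangian branches are transverse, and it then has a degree \(\deg q\). Where the fronts are smooth, \(\deg q\) is the difference of the Maslov potentials plus the Morse index of the difference of heights. The degree of a chord in the DGA is \(\deg q-1\). A corner from \(j^1u\) to \(L\) is denoted by its point \(p\in L\), and its degree by \(\deg_up\).

Let \(L\) be chord generic, and let \(r:\pi_0(L)\to\Z_{>0}\). A \emph{pre-representation} \(\epsilon\) of rank \(r\) consists of a local system \(V\) of free \(\kk\)-modules of rank \(r\) on \(L\), and a map \(\epsilon(c):V_p\to V_{p'}\) for each Reeb chord \(c=(p,p')\) of \(L\) with \(\deg c=1\). The branes \(j^1u\) always carry the constant local system \(\kk\). Set
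\[C(L,L')=\bigoplus_{q=(p,p')}\Hom(V_p,V'_{p'})[-\deg q],\]
where for \(L=L'\) we only use Reeb chords. For \(I\subset\R\), let \(C^I\) be the part with action in \(I\).

The operation \(m_k\) counts rigid holomorphic polygons in \(T^*X\) with inputs \(q_1,\dots,q_k\) and output \(q_0\). Any number of further negative punctures is allowed at Reeb chords \(c\) of the individual branes. We call these \emph{pure punctures}. A polygon is weighted by its sign, by parallel transport along its boundary, and by the maps \(\epsilon(c)\). Its area is
\begin{equation}\label{area}
A(q_0)-\sum_{i\geq1}A(q_i)-\sum_cA(c)>0.
\end{equation}
We orient the moduli spaces as in \cite[Sections 11--12]{Sei}, with background class \(w_2(X)\). By \cite{DR}, one may equally count the lifts to the symplectisation.

The \emph{curvature} of \(\epsilon\) is \(\kappa=m_0\in C(L,L)\). Its coefficient at a chord \(c\) is \(\pm\epsilon(\partial c)\), where \(\partial\) is the Chekanov-Eliashberg differential. Thus \(\kappa=0\) exactly when \(\epsilon\) is a \emph{representation} of the DGA. Representations of rank \(1\) are augmentations. Let \(\lambda(\epsilon)\in(0,\infty]\) be the least action of a chord that occurs in \(\kappa\).

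\subsection{The augmentation category}\label{augcat}

We follow \cite[Section 3]{Liu1}. Identify a neighbourhood of a brane \(\Lambda\) with a neighbourhood of the zero section of \(J^1\Lambda\), preserving contact forms. Choose small functions \(h_1<h_2<\cdots\) on \(\Lambda\), and call \(\Lambda^i=j^1h_i\) the \emph{copies}. As in \cite{Liu1}, the copies and the almost complex structure \(J\) are generic, so that every finite union of copies is chord generic and its disks with one positive puncture are regular. We take \(J\) with finite geometry at infinity \cite{EES2}.

The strictly unital \(A_\infty\)-category \(\cO\) has objects \((i,\epsilon)\), where \(\epsilon\) is a rank \(r\) representation of \(\Lambda^i\). We call \(i\) the \emph{level}. For \(i<j\),
\[\cO((i,\epsilon),(j,\epsilon'))=C^{(0,\infty)}(\Lambda^i,\Lambda^j).\]
The only other morphisms are multiples of the identities.

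\begin{defn}
Let \(P,Q\) be objects of strictly increasing level. A class \(w\in H^0\cO(P,Q)\) is a \emph{continuation class} if multiplication by \(w\) is an isomorphism \(H^*\cO(Q,R)\to H^*\cO(P,R)\) for every \(R\) of higher level than \(Q\). The category \(\Rep^r(\Lambda)\) is the localisation of \(\cO\) at all continuation classes, and \(\Aug(\Lambda)=\Rep^1(\Lambda)\).
\end{defn}

For \(r=1\) and a field of characteristic \(2\), Liu localises at the sums of the minima of \(h_{i+1}-h_i\). By \cite[Lemma 3.14]{Liu1} and its proof, this does not change the cohomology of morphisms between objects of strictly increasing level. So those classes are continuation classes, and Theorem \ref{main} will show that the two localisations agree.

\subsection{Microlocal sheaves}

Let \(M=X\times\R\), and let \(\tau\) be the coordinate dual to \(z\). Identify \(J^1X\) with \(\{\tau>0\}/\R_{>0}\) by \((x,y,z)\mapsto(x,z;-y,1)\). For \(F\in D^b(M)\) and \(Z\subset J^1X\), we write \(\ms(F)\subset Z\) if every nonzero covector in the microsupport of \(F\) lies in the cone over \(Z\).

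If \(p\in j^1u\), the \emph{microstalk} \(\mathfrak m_{u,p}F\) is the stalk of \(R\Gamma_{\{z\geq u\}}F\) at \((x(p),z(p))\). We say that \(F\) is \emph{pure of rank \(r\)} along a brane \(L\) if \(\ms(F)\subset L\) near \(L\), and
\[\mathfrak m_{u,p}F\cong\kk^{r(p)}[-\deg_up]\]
whenever \(p\in j^1u\cap L\) is transverse.

\begin{defn}
\(\Sh^r(L)\) is the dg category of those \(F\in D^b(M)\) which satisfy \(\ms(F)\subset L\), are pure of rank \(r\) along \(L\), and vanish for \(z\ll0\).
\end{defn}

For smooth functions \(u\leq v\), let \(N(u,v;F)\) be the fibre of the restriction map \(R\Gamma(\{z<v\};F)\to R\Gamma(\{z<u\};F)\).

\begin{prop}[\cite{KS}]\label{facts}
Let \(F,G\in D^b(M)\).
\begin{enumerate}
\item If the \(1\)-jets of the functions on the segment from \(u\) to \(v\) avoid \(\ms(F)\) over \(\supp(v-u)\), then \(N(u,v;F)=0\). If \(j^1(u+s)\) meets \(\ms(F)\), for \(|s|\leq\theta\), only when \(s=0\) and only at \(p\), then naturally
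\[N(u-\theta,u+\theta;F)\cong N(u,u+\theta;F)\cong\mathfrak m_{u,p}F.\]
\item An element of \(H^0\mh(F,G)_p\) is represented by a diagram \(F\leftarrow F'\to G\) in which the cone of the first arrow has no microsupport near \(p\).
\item If \(F,G\) are pure along \(L\), then \(\mh(F,G)|_L\) is a local system with stalks \(\Hom(\mathfrak m_{u,p}F,\mathfrak m_{u,p}G)\), compatibly with composition. A sheaf with microsupport in \(L\) whose transverse microstalks vanish is locally constant.
\item If \(F,G\) are pure of ranks \(r,r'\) along \(L,L'\), and \(p\in L\cap L'\) is a transverse corner, then \(\mh(F,G)_p\) is a shift of a free module of rank \(r(p)r'(p)\).
\end{enumerate}
\end{prop}

Part (1) is the non-characteristic deformation lemma \cite[Proposition 2.7.2]{KS}, and (2) is \cite[Theorem 6.1.2]{KS}. For (3) and (4), see \cite[Sections 6.6, 7.2 and 7.5]{KS}, and also \cite[Part 10]{Gui} and \cite[Section 4.4]{Ike}.

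Let \(T_c\) be translation of sheaves by \(c\) in the \(z\)-direction. A sheaf with microsupport in \(\{\tau\geq0\}\) has natural \emph{translation maps} \(F\to T_cF\) for \(c\geq0\). On complexes built from sheaves \(\kk_{\{z<\omega(x)\}}\), they are induced by the inclusions of open sets. If \(F\in\Sh^r(L)\), then \(F\) has no compactly supported cohomology on any vertical line. By Verdier duality along \(M\to X\),
\begin{equation}\label{orthogonal}
\RHom(F,G)=0\quad\text{if \(G\) is locally constant on some }\{z>z_0\}\supset\supp F.
\end{equation}

\begin{thm}[\cite{GKS,Kuo}]\label{gks}
An isotopy of branes \(L_t\) induces equivalences \(K_t:\Sh^r(L_0)\to\Sh^r(L_t)\). If the isotopy is positive, there are natural maps \(F\to K_tF\). They induce isomorphisms on \(\RHom(G,-)\) and \(\RHom(-,G)\) if \(G\in\Sh^r(L')\) and \(L'\) is disjoint from every \(L_t\).
\end{thm}

Versions of the next lemma appear in \cite{Gui,Ike,Li,KL}. We recall the argument in the generality that we need.

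\begin{lem}\label{sato}
Suppose that \(\ms(F)\subset Z\) and \(\ms(G)\subset Z'\) with \(Z,Z'\) compact, and that \(\Sigma=\{c\mid Z\cap(Z'-c)\neq\emptyset\}\) is finite.
\begin{enumerate}
\item If \([a,b)\cap\Sigma=\emptyset\), then \(\RHom(F,T_{-b}G)\to\RHom(F,T_{-a}G)\) is an isomorphism.
\item For small \(\theta>0\), the fibre of the natural map \(\RHom(F,G)\to R\Gamma(J^1X;\mh(F,G))\) is \(\RHom(F,T_{-\theta}G)\).
\end{enumerate}
\end{lem}

\begin{proof}
Define \(q,s:M\times\R\to M\) by \(q(x,z,c)=(x,z)\) and \(s(x,z,c)=(x,z+c)\). Let \(H\) be the pushforward of \(R\mathcal Hom(q^{-1}F,s^{-1}G)\) to the \(c\)-line. This pushforward behaves like a proper one, since \(F\) and \(G\) are locally constant for large \(|z|\). By \cite[Propositions 5.4.4 and 5.4.14]{KS}, \(H\) is locally constant off \(\Sigma\) and has nonnegative microsupport. So its stalk at \(c\) is \(H_{c+\theta}\), and its costalk at \(c\), shifted by \(1\), is \(H_{c-\theta}\). The shifted costalk is \(\RHom(F,T_{-c}G)\), which gives (1).

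By Sato's triangle, the fibre in (2) is the cohomology of the restriction to the diagonal of the external Hom of \(F\) and \(G\) on \(M\times M\). The map \((q,s)\) is non-characteristic for this sheaf, because \(\tau>0\) on \(Z\) and \(Z'\). So the fibre is the stalk \(H_0\), which gives (2).
\end{proof}

\section{Construction of the sheaf of a representation}\label{construction}

We first set up Floer theory between the copies and a dense set of functions. We assemble the Floer complexes into one auxiliary complex (Definition \ref{bar}), and then turn it into a sheaf (Proposition \ref{sheaf}). We allow pre-representations, since the proof of essential surjectivity needs them.

\subsection{Test functions}

Fix a sequence of \emph{test functions} on \(X\), every tail of which is dense in \(C^\infty(X)\). Choose them one at a time so that the graphs of their differentials are transverse to each other and to all \(\Pi(\Lambda^i)\), with no triple points. Write \(f\succ f'\) if \(f\) comes later than \(f'\). A test function is \emph{close} to a smooth function \(u\) if it is \(C^\infty\)-close to \(u\) and late in the sequence. We abbreviate \(j^1f\) to \(f\).

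We need the operations \(m_k\) for boundary labels \(f_0\succ\dots\succ f_l\) followed by copies of nondecreasing level, where the inputs between copies are Reeb chords. A repeated copy means that a pure puncture is treated as an input. For these polygons we use consistent domain-dependent almost complex structures as in \cite[Section 9]{Sei}, without Hamiltonian terms. They are pulled back from the domain with its pure punctures filled in. They equal \(J\) outside a compact subset of \(T^*X\), near the sides labelled by copies, and on components with no test function label.

Apart from trivial strips, no such polygon is constant, so generic choices are regular. By \eqref{area}, a component without a test function label that splits off has exactly one positive puncture. It is therefore one of the regular disks of Section \ref{augcat}. Compactness and gluing now give the curved \(A_\infty\)-relations in the usual way; compare \cite[Section 4]{CDGG}. We choose the structures on strips and triangles to converge to \(J\) in \(C^\infty\) as the test functions involved become later.

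The complex \(C(f,f')\) is generated by the critical points of \(f'-f\), graded by Morse index. Each graph is Hamiltonian isotopic to the zero section, whose Floer cohomology is \(H^*(X)\). Choosing an isomorphism with the zero section for each graph, we obtain cocycles \(e_{ff'}\) generating \(H^0C(f,f')\). There are no cochains of negative degree, so
\[m_2(e_{ff'},e_{f'f''})=e_{ff''}\]
and all higher products of these cocycles vanish. Every term of \(e_{ff'}\) has action at least \(\min(f'-f)\). We make these choices over \(\Z\), or over \(\Z/2\) if no spin structure is given. Consequently, if \(f'-f\) has only one local minimum, then \(e_{ff'}\) is that minimum up to sign.

We use two local facts about holomorphic curves.

\begin{lem}\label{confine}
Fix finitely many smooth functions and copies, and a closed disk \(D\) in one of the copies. Suppose that \(\Pi(\partial D)\) meets no other branch of the corresponding Lagrangians. There is \(\hbar>0\) such that, when the functions are replaced by sufficiently close test functions, no strip or triangle of area less than \(\hbar\) has boundary passing through \(\partial D\).
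\end{lem}

\begin{proof}
Each point of \(\Pi(\partial D)\) is the centre of a ball of fixed radius that meets only one branch. Apply the monotonicity inequality in this ball. Its constant is uniform, because the almost complex structures are uniformly tame.
\end{proof}

\begin{lem}\label{triangle}
Consider three Lagrangian branches through one point. The first is the graph of a differential, the last belongs to a copy, and the middle one is of either kind. Suppose that their corners are transverse and satisfy \(\deg q_{01}+\deg q_{12}=\deg q_{02}\). When the functions are replaced by sufficiently close test functions, there is exactly one triangle with the corresponding corners. It is regular and lies near the given point.
\end{lem}

\begin{proof}
Before the replacement, consider the constant triangle. Its linearised operator has index \(0\). An element of the kernel is a holomorphic triangle with linear Lagrangian boundary conditions that decays at the punctures. It has zero area by Stokes' theorem, so it vanishes. Thus the constant triangle is regular, and by the implicit function theorem it deforms to a locally unique regular triangle.

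By \eqref{area}, the area of any triangle with these corners tends to \(0\) as the test functions converge. Monotonicity then forces uniform convergence to the constant map. Elliptic estimates and exponential decay at the transverse corners improve this to \(W^{1,p}\)-convergence. So the triangle is the one already found.
\end{proof}

\subsection{An auxiliary complex}

Let \(L\) be a copy with a pre-representation \(\epsilon\).

\begin{defn}\label{bar}
A \emph{word} \(\beta=(f_0,\dots,f_l;p)\) consists of test functions \(f_0\succ\dots\succ f_l\) and a corner \(p\) from \(f_l\) to \(L\). Its \emph{weight} is the function
\[\omega_\beta=f_0+\sum_{i<l}\min(f_{i+1}-f_i)+A(p)\]
on \(X\). Put \(V_\beta=V_p[l-\deg p]\) and \(B=\bigoplus_\beta V_\beta\). For \(\zeta\in V_p\), define
\begin{align*}
d(f_0,\dots,f_l;\zeta)={}&\sum_{i<l}\pm(f_0,\dots,\widehat{f_i},\dots,f_l;\zeta)\\
&+\sum_{i\leq l}\pm\bigl(f_0,\dots,f_i;m(e_{f_if_{i+1}},\dots,e_{f_{l-1}f_l},\zeta)\bigr),
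\end{align*}
with the signs of the bar construction. Given composable combinations of Reeb chords \(\xi_1,\dots,\xi_k\) leading from \(L\) to a copy \(L'\), define \(\rho(\xi_1,\dots,\xi_k):B\to B'\) by the second sum, with the \(\xi_i\) inserted after \(\zeta\). Primes denote objects attached to \(L'\).
\end{defn}

By \eqref{area}, \(d\) does not decrease weights pointwise, and \(\rho(\xi_1,\dots,\xi_k)\) raises them by at least the total action of the \(\xi_i\). The \(A_\infty\)-relations give
\begin{equation}\label{curved}
d^2=\pm\rho(\kappa),\qquad d\rho(\xi)\pm\rho(\xi)d=\pm\rho(m_1\xi)\pm\rho(\kappa,\xi)\pm\rho(\xi,\kappa').
\end{equation}
For representations, \(d\) and \(\rho\) define an \(A_\infty\)-functor from \(\cO\) to complexes. If \(\xi\in C(L,L)\) has degree \(1\), then by definition
\begin{equation}\label{vary}
d_{\epsilon+\xi}=d_\epsilon\pm\rho(\xi)\pm\rho(\xi,\xi)\pm\cdots.
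\end{equation}

For an upper semicontinuous function \(u:X\to[-\infty,\infty)\), let \(B(u)\) be spanned by the words with \(\omega_\beta>u\) everywhere. For real numbers with \(0<b-a\leq\lambda(\epsilon)\), set
\[B_{a,b}(u)=B(u+a)/B(u+b).\]
This is a complex by \eqref{curved}, and \(u\leq v\) gives a map \(B_{a,b}(v)\to B_{a,b}(u)\). If \(u_j\) decreases to \(u\), then compactness of \(X\) gives
\begin{equation}\label{continuity}
B_{a,b}(u)=\varinjlim B_{a,b}(u_j).
\end{equation}

\begin{lem}\label{compute}
Let \(f^1\prec f^2\prec\cdots\) be test functions, and let \(t_j\) be constants such that \(g_j=f^j+t_j\) strictly decreases and converges uniformly to \(u\). Then
\[H^*B_{a,b}(u)=\varinjlim H^*C^{[a,b)}(g_j,L).\]
The transition maps, and the maps induced by inclusions \(B(v)\subset B(u)\), are given by \(m_2(e,-)\). When \(\rho(\xi)\) induces a chain map between such complexes, it is given by \(m_2(-,\xi)\).
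\end{lem}

\begin{proof}
Let \(B_j\) be the subquotient of \(B\) spanned by the words with \(f_0\preceq f^j\) and \(\min(\omega_\beta-g_j)\in[a,b)\). Then \(B_{a,b}(u)=\varinjlim B_j\). The words \((f^j;p)\) span the subcomplex \(C^{[a,b)}(g_j,L)\subset B_j\).

Placing \(f^j\) in front of a word with \(f_0\prec f^j\) does not change \(\min(\omega_\beta-g_j)\). This pairs off all the remaining words. Filter the quotient by the number of test functions other than \(f^j\) in a word. The filtration is finite and each graded piece is the cone of an isomorphism, so the quotient is acyclic. The words \((f',f;p)\) give homotopies between the inclusions and \(m_2(e_{f'f},-)\). The claim about \(\rho\) is its definition on words with \(l=0\).
\end{proof}

For smooth \(u\) we always take \(f^j\to u\) in \(C^\infty\). It follows that \(B_{a,b}(u)\) is acyclic if no corner from \(j^1u\) to \(L\) has action in \([a,b]\).

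\begin{lem}\label{thin}
Let \(u\leq v\) be smooth, and suppose that all points of \(j^1u\cap L\) and \(j^1v\cap L\) are transverse corners. For small \(\theta>0\),
\[H^*B_{-\theta,\theta}(u)\cong\bigoplus_{p\in j^1u\cap L}V_p[-\deg_up].\]
The map \(H^*B_{-\theta,\theta}(v)\to H^*B_{-\theta,\theta}(u)\) has no entries between different points of \(L\). If \(u=v\) near \(x(p)\), its entry at \(p\) is \(\pm1\). The isomorphism is canonical up to signs, and all the signs are independent of \(\epsilon\).
\end{lem}

\begin{proof}
For large \(j\), the generators of \(C^{[-\theta,\theta)}(g_j,L)\) correspond to the points of \(j^1u\cap L\), and their actions tend to \(0\). So the areas of the strips and triangles in Lemma \ref{compute} tend to \(0\). By Lemma \ref{confine}, their sides on \(L\) stay in small disks. Hence the differential vanishes, and the transition maps and the map from \(v\) to \(u\) are diagonal. Their entries are integers independent of \(\epsilon\). It remains to show that the entry at \(p\) is \(\pm1\) when \(u=v\) near \(x(p)\). The case \(u=v\) covers the transition maps.

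Choose a Morse function \(\phi\geq0\) on \(X\) whose only local minimum is \(\phi(x(p))=0\). Put \(\underline u=u-\chi\circ\phi\), where \(\chi(0)=0\) and \(\chi'>0\). Take \(\chi'(0)\) so small that \(p\) is a transverse corner for \(\underline u\) of degree \(\deg_up\). Take \(\chi'\) to be a large constant outside a small interval \([0,t_0]\), where \(u=v\) on \(\{\phi\leq t_0\}\). Then \(u-\underline u\) and \(v-\underline u\) are Morse functions whose only local minimum is \(x(p)\). After a small perturbation away from \(x(p)\), we also have \(j^1\underline u\cap L=\{p\}\).

If \(\underline f\) is close to \(\underline u\) and \(f\) is close to \(u\) or \(v\), then \(e_{\underline ff}\) is the unique minimum up to sign. By Lemma \ref{triangle}, the entry of \(m_2(e_{\underline ff},-)\) at \(p\) is \(\pm1\). Since \(m_2(e_{\underline ff},e_{ff'})=e_{\underline ff'}\), the same holds for \(m_2(e_{ff'},-)\).
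\end{proof}

\begin{lem}\label{descent}
The complexes \(B_{a,b}\) have the following properties.
\begin{enumerate}
\item If \(u\leq v\) are smooth and the \(1\)-jets of the functions on the segment between them avoid \((L-a)\cup(L-b)\), then \(B_{a,b}(v)\to B_{a,b}(u)\) is a quasi-isomorphism.
\item For all upper semicontinuous \(u,v\), the total complex of
\[B_{a,b}(\max(u,v))\to B_{a,b}(u)\oplus B_{a,b}(v)\to B_{a,b}(\min(u,v))\]
is acyclic.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let \(u_s\) be the segment. For a small \(\theta\) independent of \(s\), the map \(B_{a,b}(u_s+\theta)\to B_{a,b}(u_s)\) has acyclic kernel \(B_{0,\theta}(u_s+b)\) and acyclic cokernel \(B_{0,\theta}(u_s+a)\). For nearby \(s\leq s'\) we have
\[u_s\leq u_{s'}\leq u_s+\theta\leq u_{s'}+\theta.\]
Both composites of two consecutive maps are quasi-isomorphisms, so all three maps are.

(2) Consider pairs \((w+\chi_1,w+\chi_2)\) of smooth functions, where \(\chi_1,\chi_2\geq0\) have disjoint supports. These pairs are uniformly dense among continuous pairs: approximate \(\min(u,v)\), \((u-v)_+\) and \((v-u)_+\). By \eqref{continuity}, it suffices to treat them. We may take \(w\) generic, so that all corners from the four functions
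\[w,\quad w+\chi_1,\quad w+\chi_2,\quad w+\chi_1+\chi_2\]
to \(L\) are transverse, and none has action \(a\) or \(b\).

Subdividing \([a,b]\) reduces us to a small interval around one action. By Lemma \ref{thin}, the square of cohomology groups then splits as a sum over points \(p\in L\). Each \(x(p)\) lies outside the support of some \(\chi_i\). In the summand of \(p\), the two parallel maps that remove \(\chi_i\) are isomorphisms. So the total complex is acyclic.
\end{proof}

\subsection{The sheaves}

Define graded sheaves on \(M\) by
\[\cS_a=\bigoplus_\beta V_\beta\otimes\kk_{\{z<\omega_\beta-a\}},\qquad\cS_{a,b}=\cS_a/\cS_b.\]
The operators \(d\) and \(\rho\) act on them, because they do not decrease weights. If \(b-a\leq\lambda(\epsilon)\), then \(\cS_{a,b}\) is a complex. If \(b-a\) is less than the action of every Reeb chord of \(L\), this complex depends only on \(V\).

\begin{prop}\label{sheaf}
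Let \(0<b-a\leq\lambda(\epsilon)\). Then \(\cS_{a,b}\) lies in \(D^b(M)\), and
\[\ms(\cS_{a,b})\subset(L-a)\cup(L-b).\]
Let \(0<t-s\leq b-a\). Suppose that \(j^1(u+s)\) and \(j^1(u+t)\) avoid \(L-a\), and that \(j^1(u+c)\) avoids \(L-b\) for \(c\in[s,t]\). Then there is a natural isomorphism
\begin{equation}\label{windows}
N(u+s,u+t;\cS_{a,b}[1])\cong B_{s,t}(u+a).
\end{equation}
In particular, \(\cS_{a,b}[1]\) is pure of rank \(r\) along \(L-a\).
\end{prop}

\begin{proof}
Write \(\cS=\cS_{a,b}\) and \(Z=(L-a)\cup(L-b)\). We first compute sections over graphs. Let \(u\) be continuous and \(K\subset X\) compact. Let \(u_K\) equal \(u\) on \(K\) and \(-\infty\) elsewhere. A word of \(B(u_K+a)\) defines a section of \(\cS\) over the graph of \(u|_K\). This gives a map
\[B_{a,b}(u_K)\to R\Gamma(\operatorname{graph}(u|_K);\cS).\]
Its cone \(Q(K)\) is acyclic when \(K\) is empty or a point. The functor \(Q\) takes decreasing intersections to colimits by \eqref{continuity}, and satisfies Mayer-Vietoris by Lemma \ref{descent}(2).

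These properties force \(Q\) to be acyclic. For \(K\) inside a coordinate cube, induct on the dimension of the cube. A nonzero class remains nonzero on one of the two halves, so by repeated bisection it is nonzero at a point, which is impossible. Mayer-Vietoris then handles every \(K\).

The stalks of \(\cS\) are colimits of complexes \(B_{a,b}(v)\). Degrees of corners from graphs to \(L\) are uniformly bounded, so \(\cS\in D^b(M)\) by Lemma \ref{compute}. The same lemma shows that the stalks vanish for \(z\ll0\).

On a compact vertical segment, restriction to the top point is an isomorphism on the cohomology of each summand of \(\cS\), and hence of \(\cS\). The microlocal cut-off lemma \cite[Proposition 5.2.3]{KS} shows that the microsupport lies in \(\{\tau\geq0\}\). By base change and the computation over graphs, \(R\Gamma(\{z\leq u\};\cS)\cong B_{a,b}(u)\). Exhaust \(\{z<u\}\) by the sets \(\{z\leq u-\theta\}\) and apply Lemma \ref{descent}(1). We obtain
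\begin{equation}\label{open}
R\Gamma(\{z<u\};\cS)\cong B_{a,b}(u)\quad\text{if }j^1u\cap Z=\emptyset.
\end{equation}

Now let \(p\notin Z\), and take a germ with \(1\)-jet \(p\). Extend it to a function \(u\) with \(j^1u\cap Z=\emptyset\), which is a generic condition. By \eqref{open} and Lemma \ref{descent}(1), \(N(u,u+\chi;\cS)=0\) for every \(C^1\)-small bump function \(\chi\geq0\) at \(x(p)\). The sets \(\{u\leq z<u+\chi\}\) form a neighbourhood basis of \((x(p),z(p))\) in \(\{z\geq u\}\). So \(\mathfrak m_{u,p}\cS=0\), and the microsupport in \(\{\tau>0\}\) lies in \(Z\).

The remaining nonzero covectors of the microsupport lie in \(\{\tau=0\}\). By involutivity \cite[Proposition 6.5.2 and Theorem 6.5.4]{KS}, they form a set invariant under vertical translation. It is empty, since \(\cS\) vanishes for \(z\ll0\).

Finally, the map \(B_{a,b}(u+t)\to B_{a,b}(u+s)\) has acyclic kernel \(B_{s,t}(u+b)\) and cokernel \(B_{s,t}(u+a)\). With \eqref{open}, this gives \eqref{windows}. Purity follows from Proposition \ref{facts}(1) and Lemma \ref{thin}.
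\end{proof}

If \(\epsilon\) is a representation, define
\[Y(\epsilon)=\bigoplus_\beta V_\beta\otimes\kk_{\{z\geq\omega_\beta\}}.\]
The operators \(\rho\) make \(Y\) an \(A_\infty\)-functor from \(\cO\) to complexes of sheaves. Writing \(B_M\) for the constant sheaf with fibre \(B\), we have exact sequences compatible with \(\rho\):
\begin{equation}\label{ses}
0\to\cS_c\to B_M\to T_{-c}Y(\epsilon)\to0.
\end{equation}

\begin{cor}\label{Y}
\(Y(\epsilon)\) lies in \(\Sh^r(L)\). The morphism \(Y(\epsilon)\to\cS_0[1]\to\cS_{0,\eta}[1]\) is invertible on microstalks along \(L\) if \(\eta>0\) is less than the action of every chord of \(L\).
\end{cor}

\begin{proof}
If \(u<\min_Lz\), then \(B/B(u)=\varinjlim_cB_{-c,0}(u)\) is acyclic. So the stalks of \(Y(\epsilon)\) vanish for \(z<\min_Lz\). The kernel of \(Y(\epsilon)\to T_cY(\epsilon)\) is \(\cS_{-c,0}\). It follows that \(Y(\epsilon)\cong\cS_{-c,0}\) on \(\{z<c+\min_Lz\}\). Letting \(c\) grow, we see that \(Y(\epsilon)\) is bounded and has microsupport in \(L\). Neither \(B_M\) nor, by \eqref{ses}, \(\cS_\eta\) has microsupport on \(L\). This proves the second claim, and hence purity.
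\end{proof}

\section{Equivalence with the sheaf category}\label{equivalence}

We show that \(Y\) is fully faithful between strictly increasing levels and essentially surjective on each level. Then we localise.

\subsection{Morphisms}

Let \(L=\Lambda^i\) and \(L'=\Lambda^j\), with \(i\leq j\), carry pre-representations, which are equal if \(i=j\). Let \(F\in\Sh^r(L)\). The set
\[\Sigma=\{c\mid L\cap(L'-c)\neq\emptyset\}\]
is finite. Fix \(\eta>0\) smaller than every gap in \(\Sigma\cup\{0\}\), and smaller than the action of every Reeb chord of \(L\) or \(L'\).

\begin{lem}\label{jumps}
If \(b-a\leq\eta\) and \([a,b)\cap\Sigma=\emptyset\), then \(\RHom(F,\cS'_{a,b})=0\). If \(\ell\in\Sigma\), then
\[\RHom(F,\cS'_{\ell,\ell+\eta})\cong R\Gamma\bigl(L\cap(L'-\ell);\mh(F,\cS'_{\ell,\ell+\eta})\bigr).\]
\end{lem}

\begin{proof}
After subdividing, we may assume that \(\theta=b-a\) is so small that \([a-\theta,b)\) misses \(\Sigma\). The translation map \(\cS'_{a,b}\to\cS'_{a-\theta,a}\) is zero. By Lemma \ref{sato}(1), it induces an isomorphism on \(\RHom(F,-)\). This proves the first claim. The second follows from the first and Lemma \ref{sato}(2).
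\end{proof}

Let \(\ell>0\) and \(\xi\in C^{\{\ell\}}(L,L')\). The right side of the second equation in \eqref{curved} raises weights by at least \(\ell+\eta\). So \(\rho(\xi)\) is a chain map \(\cS_{0,\eta}\to\cS'_{\ell,\ell+\eta}\). The following is our main computation.

\begin{prop}\label{key}
Let \(\varphi_0:F\to\cS_{0,\eta}[1]\) be invertible on microstalks along \(L\). For every positive \(\ell\in\Sigma\), the map
\[C^{\{\ell\}}(L,L')\to H^*\RHom(F,\cS'_{\ell,\ell+\eta}[1]),\qquad\xi\mapsto\rho(\xi)\varphi_0,\]
is an isomorphism.
\end{prop}

\begin{proof}
By Lemma \ref{jumps} and Proposition \ref{facts}(4), both sides are free of the same finite rank.

Let \(c=(p,p')\) be a chord of action \(\ell\). Rotate the tangent plane of \(\Pi(L)\) at \(p\) by a small angle, in the direction that makes the corner from the rotated plane to \(L\) have degree \(0\). The rotated plane is transverse to the cotangent fibre, so it is tangent to the graph of some \(du\) with \(p\in j^1u\). By construction,
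\[\deg_up+\deg c=\deg_up'.\]
Choose \(u\) generically away from \(x(p)\), so that \(j^1u\) meets the union of \(L\), \(L-\eta\), \(L'-\ell\) and \(L'-\ell-\eta\) only at \(p\).

By \eqref{windows} and Lemmas \ref{compute} and \ref{thin}, \(\mathfrak m_{u,p}(\rho(\xi))\) is the map \(V_p\to V'_{p'}\) given by \(m_2(-,\xi)\), for a test function close to \(u\). The triangles involved have arbitrarily small area. By Lemma \ref{confine}, chords other than \(c\) do not contribute. By Lemma \ref{triangle}, the chord \(c\) contributes exactly one triangle. Thus \(\mathfrak m_{u,p}(\rho(\xi))\) is the coefficient of \(\xi\) at \(c\), up to sign.

Taking these microstalks for all \(c\), and composing with the inverses of \(\mathfrak m_{u,p}(\varphi_0)\), gives a left inverse of the map in the statement. A split injection between free modules of the same finite rank is an isomorphism.
\end{proof}

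To pass between windows, we use a cochain model. Choose a bounded above resolution \(F^\bullet\to F\) by direct sums of sheaves \(\kk_U\), with \(U\) open. Let \(I\) be the Godement resolution, truncated at a length large enough that all its terms are flabby. It is an exact \(\kk\)-linear functor. Set
\[D_c=\Hom^\bullet(F^\bullet,I\cS'_c)[1].\]
These graded modules decrease with \(c\). They carry a total differential \(d\), whose square is composition with \(\pm\rho(\kappa')\). For \(b-a\leq\lambda(\epsilon')\), the complex \(D_a/D_b\) computes \(\RHom(F,\cS'_{a,b}[1])\). If \(\epsilon'\) is a representation, then \eqref{orthogonal} and \eqref{ses} give
\begin{equation}\label{D}
D_c\simeq\RHom(F,T_{-c}Y(\epsilon')),\quad\text{which is acyclic for }c\gg0.
\end{equation}

\begin{prop}\label{faithful}
For \(i<j\), the map \(Y:\cO((i,\epsilon),(j,\epsilon'))\to\RHom(Y(\epsilon),Y(\epsilon'))\) is a quasi-isomorphism.
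\end{prop}

\begin{proof}
Take \(F=Y(\epsilon)\), and let \(\delta:F^\bullet\to I\cS_0[1]\) represent the connecting morphism of \eqref{ses}. Then \(\xi\mapsto\rho(\xi)\delta\) is a chain map that sends \(C^{[c,\infty)}(L,L')\) to \(D_c\) for all \(c\geq0\). Under \eqref{D} it induces \(Y\) on cohomology, because \(\rho\) is compatible with \eqref{ses}.

Divide \([0,\infty)\) into the intervals \([\ell,\ell+\eta)\), for positive \(\ell\in\Sigma\), and half-open intervals of length at most \(\eta\) that miss \(\Sigma\). On the first kind, the map is a quasi-isomorphism by Corollary \ref{Y} and Proposition \ref{key}. On the second kind, both sides are acyclic by Lemma \ref{jumps}. Both \(C^{[c,\infty)}\) and \(D_c\) are acyclic for \(c\gg0\), so the result follows.
\end{proof}

\subsection{Objects}

Now let \(L'=L\). For a local system \(V\) on \(L\), write \(G_V=\cS_{0,\eta}[1]\). Write \(G\) for this sheaf when \(V=\kk\). We first check that twisting Floer theory by \(V\) twists the sheaf microlocally by \(V\).

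\begin{lem}\label{twist}
\(\mh(G,G_V)|_L\cong V\).
\end{lem}

\begin{proof}
Let \(E\) be the local system on the left, and let \(Z=L\cup(L-\eta)\). Say that \(u\) is \emph{adapted} to \(p\in L\) if \(j^1u\cap Z=\{p\}\) and \(p\) is isolated among the corners from \(j^1u\) to \(L\). If \(p\) is also transverse, then \eqref{windows} and Lemma \ref{thin} give \(\mathfrak m_{u,p}G_V=\mathfrak m_{u,p}G\otimes V_p\). Proposition \ref{facts}(3) then gives an isomorphism
\[\vartheta_{u,p}:E_p\to V_p.\]
It depends only on the germ of \(u\) at \(x(p)\). Indeed, two adapted functions with the same germ lie above a third one with that germ, and Lemma \ref{thin} compares each of them with the third. We will show that \(\vartheta_{u,p}\) is independent of \(u\) and locally constant in \(p\).

Let \(u_0\) be adapted to \(p_0\), not necessarily transversely. Consider the groups \(H^*N(u+s,u+t;-)\) as in \eqref{windows}, with \(u\) near \(u_0\) and \(s,t\) small. They are related by restriction maps and connecting maps. By Lemmas \ref{confine} and \ref{compute}, the groups and the maps are computed by polygons whose sides on \(L\) stay in a disk around \(p_0\). Hence
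\begin{equation}\label{local}
H^*N(u+s,u+t;G_V)=H^*N(u+s,u+t;G)\otimes V_{p_0},
\end{equation}
compatibly with these maps.

We claim that any \(\psi\in E_{p_0}\) also acts compatibly on these groups. Represent it by \(G\leftarrow G'\to G_V\), where the cone of the first arrow has no microsupport in a neighbourhood \(\Omega\) of \(p_0\). Choose a cut-off function \(\chi\), equal to \(1\) near \(x(p_0)\) and supported where \(j^1u_0\) lies in \(\Omega\). Fix a small \(\sigma>0\). For \(u\) sufficiently near \(u_0\), put
\[u^\flat=\chi u+(1-\chi)(u_0-\sigma)\leq u.\]
By Proposition \ref{facts}(1), \(N(u^\flat,u;-)\) vanishes on \(G\) and \(G_V\), and \(N(u^\flat,v^\flat;-)\) vanishes on the cone. So we obtain maps
\[N(u,v;G)\cong N(u^\flat,v^\flat;G')\to N(u^\flat,v^\flat;G_V)\cong N(u,v;G_V),\]
which are natural in \(u\leq v\). On microstalks at points \(p\) near \(p_0\), they give the action of the parallel transport of \(\psi\). This proves the claim.

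Together with \eqref{local}, the claim has the following consequence. If two microstalks of \(G\) near \(p_0\) are related by an invertible restriction or connecting map, then the two isomorphisms \(\vartheta\) agree under parallel transport. We apply this in two cases.

First, let \(p_0\) be transverse, and let \(u\) be near \(u_0\) and adapted to a nearby point. The restriction \(N(u_0-\theta,u_0+2\theta;G)\to N(u-2\theta,u+\theta;G)\) is invertible. So \(\vartheta\) is locally constant in families of transverse germs. In particular it depends only on the \(2\)-jet, since the germs with a given \(2\)-jet form a convex set.

Second, let \(p_0\) be a birth-death tangency. The group \(N(u-\theta,u+\theta;G)\) is independent of \(u\) near \(u_0\). It is zero, since some nearby functions have no corner near \(p_0\). Other nearby functions have two transverse corners near \(p_0\), with distinct actions and consecutive degrees. The connecting map between their microstalks is therefore invertible, and \(\vartheta\) agrees at the two corners.

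The pairs consisting of \(p\in L\) and a \(2\)-jet extending \(p\) form an affine bundle over \(L\). Outside a set of codimension at least \(2\), the non-transverse pairs form a smooth wall, on which the two tangent planes meet in a line. At a point of the wall, a generic cubic term produces a birth-death tangency, whose two corners lie on opposite sides of the wall. So \(\vartheta\) does not change across the wall. It therefore descends to an isomorphism of local systems on \(L\).
\end{proof}

\begin{prop}\label{surjective}
Every \(F\in\Sh^r(L)\) is isomorphic to \(Y(\epsilon)\) for a representation \(\epsilon\) of rank \(r\).
\end{prop}

\begin{proof}
Let \(V\) be the dual of the rank \(r\) local system \(\mh(F,G)|_L\). Composition and Lemma \ref{twist} give \(\mh(F,G_V)|_L\cong V^*\otimes V\). By Lemma \ref{jumps} with \(\ell=0\), the identity section comes from a morphism \(\varphi_0:F\to G_V\). This morphism is invertible on microstalks along \(L\).

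Fix \(V\). The graded modules \(D_c\) are then fixed, and only their differential \(d_\epsilon\) depends on the pre-representation \(\epsilon\). Let \(\varphi\in D_0\) be an element of degree \(0\) whose image in \(D_0/D_\eta\) is a cocycle representing \(\varphi_0\). Say that \((\epsilon,\varphi)\) is a \emph{solution to order \(a\)} if
\[\lambda(\epsilon)\geq a\qquad\text{and}\qquad d_\epsilon\varphi\in D_a.\]
Setting every \(\epsilon(c)\) to zero gives a solution to order \(\eta\). We show how to raise the order \(a\geq\eta\).

Suppose that \(a\notin\Sigma\). Let \(b\) be the smaller of \(a+\eta\) and the next element of \(\Sigma\), if there is one. Then \(\lambda(\epsilon)\geq b\), so \(d_\epsilon\varphi\) is a cocycle in \(D_a/D_b\). This complex is acyclic by Lemma \ref{jumps}. Adding an element of \(D_a\) to \(\varphi\) gives a solution to order \(b\).

Suppose that \(a\in\Sigma\), and let \(b=a+\eta\). Let \(\kappa_a\) be the part of the curvature with action \(a\). In \(D_a/D_b\), equation \eqref{curved} gives
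\[d(d_\epsilon\varphi)=\pm\rho(\kappa_a)\varphi.\]
So the class \(\rho(\kappa_a)\varphi_0\) vanishes. By the injectivity in Proposition \ref{key}, \(\kappa_a=0\). Thus \(d_\epsilon\varphi\) is a cocycle of degree \(1\) in \(D_a/D_b\). By the surjectivity in Proposition \ref{key}, its class is \(\rho(\xi)\varphi_0\) for some \(\xi\in C^{\{a\}}(L,L)\) of degree \(1\).

By \eqref{vary}, replacing \(\epsilon\) by \(\epsilon\pm\xi\), with the appropriate sign, makes this class zero. By \eqref{area}, the replacement only changes the curvature at actions greater than \(a\). So \(\lambda(\epsilon)\geq b\). Adding an element of \(D_a\) to \(\varphi\) again gives a solution to order \(b\).

After finitely many steps, the order \(a\) is as large as we wish. Then \(\epsilon\) is a representation, and \(D_a\) is acyclic by \eqref{D}. One last correction makes \(\varphi\) a cocycle. By \eqref{D}, it defines a morphism \(F\to Y(\epsilon)\) whose composite with \(Y(\epsilon)\to G_V\) is \(\varphi_0\). By Corollary \ref{Y}, this morphism is invertible on microstalks. Its cone is locally constant by Proposition \ref{facts}(3), and vanishes for \(z\ll0\). So the cone is zero.
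\end{proof}

\subsection{Localisation}

\begin{thm}\label{main}
Let \(X\) be a connected manifold, not necessarily closed, and let \(\Lambda\subset J^1X\) be a brane. Fix a rank \(r\), and choose copies and \(J\) as in Section \ref{augcat}. Then every object of \(\cO\) is the source of a continuation class. If \(W\) is any set of continuation classes that contains one with each source, then
\[\cO[W^{-1}]\simeq\Sh^r(\Lambda).\]
\end{thm}

\begin{proof}
First let \(X\) be closed. Put \(\Lambda^0=\Lambda^1-\theta\) for a small \(\theta>0\), and let \(\mathcal C=\Sh^r(\Lambda^0)\). By Theorem \ref{gks}, \(\mathcal C\simeq\Sh^r(\Lambda)\). Move \(\Lambda^0\) to \(\Lambda^1\) by translation, and then to \(\Lambda^i\) by linear interpolation from \(h_1\) to \(h_i\). This positive isotopy gives an equivalence \(K_i:\mathcal C\to\Sh^r(\Lambda^i)\) and maps \(E\to K_iE\). They induce isomorphisms
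\begin{align}
\RHom(E',E)&\to\RHom(E',K_iE)&&\text{for }E'\in\mathcal C,\label{first}\\
\RHom(K_iE,F)&\to\RHom(E,F)&&\text{for }F\in\Sh^r(\Lambda^j),\ j>i.\label{second}
\end{align}
For \eqref{first}, use Lemma \ref{sato}(1) during the translation and Theorem \ref{gks} afterwards. For \eqref{second}, the whole isotopy is disjoint from \(\Lambda^j\).

Send an object \(P\) of \(\cO\) to the \(\mathcal C\)-module \(\RHom(-,Y(P))\). If \(Y(P)\cong K_iE\), this module is represented by \(E\), by \eqref{first}. The Yoneda lemma therefore gives an \(A_\infty\)-functor \(\Psi:\cO\to\mathcal C\). By Proposition \ref{faithful} and \eqref{second}, it is a quasi-isomorphism on morphisms between objects of strictly increasing level. By Proposition \ref{surjective}, it is essentially surjective on each level.

By the Yoneda lemma again, \(w\) is a continuation class if and only if \(\Psi(w)\) is invertible. In particular every object is the source of one, and \(\Psi\) induces an essentially surjective functor \(\cO[W^{-1}]\to\mathcal C\).

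Given an object \(Q_0\), choose a sequence \(Q_0\to Q_1\to\cdots\) in \(W\). Its levels tend to infinity, so
\[\varinjlim_jH^*\cO(P,Q_j)\cong H^*\mathcal C(\Psi P,\Psi Q_0)\]
for every \(P\). As a functor of \(P\), this colimit takes every element of \(W\) to an isomorphism. Under that hypothesis, \cite[Lemma 3.16]{GPS1} says that the colimit is unchanged by localisation. So it equals
\[\varinjlim_jH^*\cO[W^{-1}](P,Q_j)=H^*\cO[W^{-1}](P,Q_0).\]
This proves full faithfulness.

Now let \(X\) be noncompact. The disks counted in \(\cO\) have bounded area. By monotonicity they stay in a fixed compact set, and this remains true if \(J\) is changed outside a larger compact set. Choose a compact connected submanifold of \(X\) of codimension \(0\) whose interior contains the projection of the larger set, and replace \(X\) by its double. This does not change \(\cO\). It does not change \(\Sh^r(\Lambda)\) either, because its objects vanish on every vertical line that misses the front of \(\Lambda\).
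\end{proof}

Theorem \ref{intro} follows, with isotopy invariance given by Theorem \ref{gks}. Taking \(W\) to consist of the sums of minima shows that the category of \cite{Liu1} is also \(\Sh^1(\Lambda)\).

\begin{rem}\label{conormals}
The statement in \cite{Liu2} about \(J^1S^2\) rests on \cite{Gao,GL}. Those papers compare augmentations of the conormal of a link with sheaves on \(\R^3\) modulo local systems, whereas our sheaves live on \(S^2\times\R\). The two settings are related by the Radon transform, so we sketch a consistency check. It is not used above.

Fix the standard Maslov potential, and work in the Verdier quotient by constant sheaves. A sheaf of microlocal rank \(1\) on \(\R^3\) is then isomorphic to a perverse one. This consists of a representation \(E\) of the link group, rank \(1\) local systems \(\Phi_s\) on the conormal tori, and equivariant maps \(f_s:E\to\Phi_s\) and \(v_s:\Phi_s\to E\). The meridians act by \(1-v_sf_s\) and \(1-f_sv_s\). Pass to the subrepresentation generated by the images of the \(v_s\), and divide by the largest subrepresentation killed by all the \(f_s\). Both steps change the sheaf only by constant sheaves. The result is determined by the \(\Phi_s\) and the matrix coefficients \(f_s\gamma v_t\), and these form an augmentation of the cord algebra. So, with these conventions, a sheaf is determined by its augmentation, as Theorem \ref{main} predicts.
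\end{rem}

\begin{thebibliography}{NRSSZ}

\bibitem[AE]{AE} J. Asplund and T. Ekholm, \emph{Chekanov-Eliashberg dg-algebras for singular Legendrians}, J. Symplectic Geom. 20 (2022).

\bibitem[AI]{AI} T. Asano and Y. Ike, \emph{Sheaf quantization and intersection of rational Lagrangian immersions}, arXiv:2005.05088.

\bibitem[BC]{BC} F. Bourgeois and B. Chantraine, \emph{Bilinearized Legendrian contact homology and the augmentation category}, J. Symplectic Geom. 12 (2014).

\bibitem[CDGG]{CDGG} B. Chantraine, G. Dimitroglou Rizell, P. Ghiggini and R. Golovko, \emph{Geometric generation of the wrapped Fukaya category of Weinstein manifolds and sectors}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem[CNS]{CNS} B. Chantraine, L. Ng and S. Sivek, \emph{Representations, sheaves and Legendrian \((2,m)\) torus links}, J. London Math. Soc. 100 (2019).

\bibitem[DR]{DR} G. Dimitroglou Rizell, \emph{Lifting pseudo-holomorphic polygons to the symplectisation of \(P\times\R\) and applications}, Quantum Topol. 7 (2016).

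\bibitem[EES1]{EES1} T. Ekholm, J. Etnyre and M. Sullivan, \emph{Orientations in Legendrian contact homology and exact Lagrangian immersions}, Internat. J. Math. 16 (2005).

\bibitem[EES2]{EES2} T. Ekholm, J. Etnyre and M. Sullivan, \emph{Legendrian contact homology in \(P\times\R\)}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[EL]{EL} T. Ekholm and Y. Lekili, \emph{Duality between Lagrangian and Legendrian invariants}, Geom. Topol. 27 (2023).

\bibitem[Fuk]{Fuk} K. Fukaya, \emph{Unobstructed immersed Lagrangian correspondence and filtered \(A_\infty\) functor}, arXiv:1706.02131.

\bibitem[Gao]{Gao} H. Gao, \emph{Augmentations and sheaves for links}, arXiv:2109.01285.

\bibitem[GKS]{GKS} S. Guillermou, M. Kashiwara and P. Schapira, \emph{Sheaf quantization of Hamiltonian isotopies and applications to nondisplaceability problems}, Duke Math. J. 161 (2012).

\bibitem[GL]{GL} H. Gao and H. Liu, \emph{Isomorphism in the augmentation category}, arXiv:2602.12555.

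\bibitem[GPS1]{GPS1} S. Ganatra, J. Pardon and V. Shende, \emph{Covariantly functorial wrapped Floer theory on Liouville sectors}, Publ. Math. IH\'ES 131 (2020).

\bibitem[GPS3]{GPS3} S. Ganatra, J. Pardon and V. Shende, \emph{Microlocal Morse theory of wrapped Fukaya categories}, Ann. of Math. 199 (2024).

\bibitem[Gui]{Gui} S. Guillermou, \emph{Sheaves and symplectic geometry of cotangent bundles}, Ast\'erisque 440 (2023).

\bibitem[GVZ]{GVZ} S. Guillermou, C. Viterbo and B. Zhang, \emph{Density of fibers for the filtered Fukaya category of \(T^*N\)}, arXiv:2602.21759.

\bibitem[IK]{IK} Y. Ike and T. Kuwagaki, \emph{Microlocal categories over Novikov rings}, arXiv:2307.01561.

\bibitem[Ike]{Ike} Y. Ike, \emph{Compact exact Lagrangian intersections in cotangent bundles via sheaf quantization}, Publ. Res. Inst. Math. Sci. 55 (2019).

\bibitem[KL]{KL} C. Kuo and W. Li, \emph{Spherical adjunction and Serre functor from microlocalization}, arXiv:2210.06643.

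\bibitem[KS]{KS} M. Kashiwara and P. Schapira, \emph{Sheaves on manifolds}, Grundlehren Math. Wiss. 292, Springer, 1990.

\bibitem[Kuo]{Kuo} C. Kuo, \emph{Wrapped sheaves}, Adv. Math. 415 (2023).

\bibitem[Li]{Li} W. Li, \emph{Estimating Reeb chords using microlocal sheaf theory}, arXiv:2106.04079.

\bibitem[Liu1]{Liu1} H. Liu, \emph{Augmentation categories in higher dimensions}, arXiv:2508.06822.

\bibitem[Liu2]{Liu2} H. Liu, \emph{Partially wrapped contact Fukaya categories of \(1\)-jet spaces}, arXiv:2611.01689.

\bibitem[NRSSZ]{NRSSZ} L. Ng, D. Rutherford, V. Shende, S. Sivek and E. Zaslow, \emph{Augmentations are sheaves}, Geom. Topol. 24 (2020).

\bibitem[RS]{RS} D. Rutherford and M. Sullivan, \emph{Sheaves via augmentations of Legendrian surfaces}, arXiv:1912.06186.

\bibitem[Sei]{Sei} P. Seidel, \emph{Fukaya categories and Picard-Lefschetz theory}, European Mathematical Society, 2008.

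\bibitem[STZ]{STZ} V. Shende, D. Treumann and E. Zaslow, \emph{Legendrian knots and constructible sheaves}, Invent. Math. 207 (2017).

\bibitem[Vit]{Vit} C. Viterbo, \emph{Sheaf quantization of Lagrangians and Floer cohomology}, arXiv:1901.09440.

\end{thebibliography}

\end{document}
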